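\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sm}[1]{S^{\min}_{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Optimal additivity violation]{Optimal additivity violation of quantum channels\\ via commuting Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimum output entropy of a product of quantum channels is at least that of each factor. We show that channels made of Gaussian matrices essentially attain this bound. For the von Neumann entropy, we find channels whose minimum output entropy tends to infinity and increases only by $o(1)$ when the conjugate channel is added. For R\'enyi orders $0<p<1$, we obtain a violation of $\log d-36/(1-p)$ in output dimension $d$, which is optimal up to the additive constant. At these orders, any fixed number of copies of a channel can have asymptotically the same minimum output entropy as one copy, and weak additivity fails.
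\end{abstract}

\maketitle

\section{Motivation from quantum information and our results}

For a quantum state $\sigma$ and $0\le p\le\infty$, let
$S_p(\sigma)=\frac1{1-p}\log\Tr\sigma^p$ be the R\'enyi entropy, with natural logarithms. Thus $S_0$ is the logarithm of the rank, $S_1$ is the von Neumann entropy, and $S_p$ is non-increasing in $p$. For a finite-dimensional quantum channel $\Phi$ put
\[
\Sm p(\Phi)=\min_\rho S_p(\Phi(\rho)).
\]
For $p\ne1$, additivity of $\Sm p$ means multiplicativity of the extremal value of $\Tr\Phi(\rho)^p$. Any two channels satisfy
\begin{equation}\label{eq:trivial}
\max\{\Sm p(\Phi),\Sm p(\Omega)\}\le\Sm p(\Phi\otimes\Omega)\le\Sm p(\Phi)+\Sm p(\Omega);
\end{equation}
see Lemma \ref{lem:entropy}. The additivity violation is the gap in the second inequality. By the first inequality, it is at most $\log d$ in output dimension $d$. We ask how close one can come to equality in the first.

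Violations were found for all $p>1$ in \cite{HW}, for $p=1$ in \cite{Has} and for $p$ near $0$ in \cite{CHLMW}. For $p>1$ their size is understood: by \cite{HW,ASW} it can be $\log d-O_p(1)$. At $p=1$, a violation of almost $\log2$ was proved in \cite{BCN}, and the Haagerup inequality was brought into the problem in \cite{Col}. Fukuda, Hasebe and Sato \cite{FHS} used Gaussian Unitary Ensembles (GUEs) and Ginibre Ensembles. Their channel $\Psi$ with $k$ Kraus operators has entropy about $\log k$. Paired with its complex conjugate $\bar\Psi$, it violates additivity for $p>1.5$, and by at least about $(\log k)/k$ for $p=1$.

More recently, violations were obtained for every $p>0$ in \cite{LLNW}, and of almost $\log 2$ at all orders at once in \cite{ZZCW}. Unbounded violations were obtained at $p=1$ in \cite{Wang,SG,CLW}, and at all orders above any given positive one in \cite{ZCW}. To our knowledge, the violations proved in these works for $0<p\le1$ are a small fraction of the entropy itself.

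We have three results. First, for the von Neumann entropy there are channels made of GUEs with
\begin{equation}\label{eq:r1}
\Sm1(\Phi)\longrightarrow\infty\qquad\text{and}\qquad
\Sm1(\Phi\otimes\bar\Phi)-\Sm1(\Phi)\longrightarrow0 .
\end{equation}
This is Theorem \ref{thm:vn}. It takes the additivity violation of \cite{FHS} to the limit allowed by \eqref{eq:trivial}, with vanishing additive error. For fermionic systems under the parity superselection rule, two copies can have the entropy of one \cite{Salek}; our channels are ordinary ones.

Second, for every $d$ there is one channel with output dimension at most $d$ such that
\begin{equation}\label{eq:r2}
\Sm p(\Phi)+\Sm p(\bar\Phi)-\Sm p(\Phi\otimes\bar\Phi)\ge\log d-\frac{36}{1-p}
\qquad\text{for all }0<p<1 .
\end{equation}
This is Theorem \ref{thm:two}. Hence the largest violation is $\log d-O_p(1)$ below order one, as it is above order one. With \eqref{eq:r1} and \cite{ASW}, it follows that at every order $p>0$ there are channels of arbitrarily large entropy with $\Sm p(\Phi\otimes\bar\Phi)\le\Sm p(\Phi)+O_p(1)$.

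Third, below order one the phenomenon extends to many copies. For every fixed $N$ there are channels with $\Sm p(\Phi)\to\infty$ and
\begin{equation}\label{eq:r3}
\Sm p(\Phi^{\otimes N})=(1+o(1))\,\Sm p(\Phi)\qquad\text{for all }0<p<1 .
\end{equation}
This is Theorem \ref{thm:many}. So weak additivity in the sense of Montanaro \cite{Mon}, that is, a bound $\Sm p(\Phi^{\otimes N})\ge c_pN\Sm p(\Phi)$ with a universal $c_p>0$, fails for every $0<p<1$.

Commuting free families were introduced to additivity questions in \cite{CY}, and they underlie \cite{Wang,ZZCW,ZCW}. Here we use commutation to satisfy the quadratic identities of Koszul complexes and Clifford algebras. These identities give joint inputs that are only \emph{linear} in the random matrices, and so have little output entropy.

Section \ref{sec:free} collects the estimates we need. Section \ref{sec:low} proves \eqref{eq:r2} and \eqref{eq:r3}, and Section \ref{sec:vn} proves \eqref{eq:r1}. Section \ref{sec:disc} states what we have not proved.

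\section{Free probability and channels given by subspaces}\label{sec:free}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt or Euclidean norm, and $\tr$ for the normalized trace. Identity tensor factors are often omitted. The letter $C$ denotes absolute constants, which may change from line to line.

\subsection{Strong convergence and Haagerup inequality}
We use the strong convergence theorem \cite{HT}: almost surely, the norm of every polynomial with matrix coefficients in independent $n\times n$ GUEs converges, as $n\to\infty$, to the norm of the same polynomial in a semi-circular system. The inequalities below are of Haagerup type; part (b) is essentially the one in \cite{FHS}.

\begin{lemma}\label{lem:gue}
Fix integers $b,h\ge1$ and $0<\epsilon\le1/100$. Almost surely, for large $n$, independent $n\times n$ GUEs $G_1,\dots,G_b$ have the following properties.
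\begin{itemize}
\item[(a)] For all $B_1,\dots,B_b\in M_h(\C)$, put $T=\sum_xB_x\otimes G_x$, $\alpha=\|\sum_xB_x^*B_x\|^{1/2}$ and $\beta=\|\sum_xB_xB_x^*\|^{1/2}$. Then
\[
\|T\|\le(1+\epsilon)(\alpha+\beta),\qquad
\Big\|T^*T-\sum_xB_x^*B_x\Big\|\le2\alpha\beta+\beta^2+\epsilon\alpha^2 .
\]
In particular, $\|\sum_xz_xG_x\|\le3\|z\|_2$ for $z\in\C^b$.
\item[(b)] $\|\sum_{x,y}z_{xy}(G_xG_y-\delta_{xy}I)\|\le4\|z\|_2$ for $z\in M_b(\C)$.
\item[(c)] $|\tr G_xG_y-\delta_{xy}|\le\epsilon$ for all $x,y$.
\end{itemize}
\end{lemma}

\begin{proof}
Realize the semi-circular system as $L_x+L_x^*$ on the full Fock space, where $L_x^*L_y=\delta_{xy}I$. In this model $T=T_++T_-$, with $T_+=\sum B_x\otimes L_x$ and $T_-=\sum B_x\otimes L_x^*$. We have $T_+^*T_+=\sum B_x^*B_x$ and $T_-T_-^*=\sum B_xB_x^*$, which gives (a) with $\epsilon=0$. The operator in (b) becomes $\sum z_{xy}(L_xL_y+L_xL_y^*+L_x^*L_y^*)$, and each of these three sums has norm at most $\|z\|_2$.

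By homogeneity we may restrict to the compact sets $\{\alpha=1\}$ and $\{\|z\|_2=1\}$. On them the norms for the GUEs are Lipschitz in the coefficients, uniformly in $n$, so strong convergence is uniform. Part (c) is the law of large numbers.
\end{proof}

\subsection{Channels given by subspaces}
A subspace $R\subset A\otimes E$ defines the channel $\Phi_R(\rho)=\Tr_E\rho$ on states supported in $R$. Up to an isometry of the input, every channel has this form, and $\bar\Phi_R=\Phi_{\bar R}$. The entropy $S_p$ of a mixture is at least the smallest entropy of its components, so pure inputs suffice.

To a non-zero Hermitian operator $\psi$ on $A\otimes E$ we attach the vector
\[
|\psi\rangle=\|\psi\|_2^{-1}\sum_{x,y}\psi_{xy}\,|x\rangle\otimes|y\rangle\in(A\otimes E)^{\otimes2}.
\]
It lies in $R\otimes\bar R$ if the range of $\psi$ lies in $R$. If $\psi=\sum_{g=1}^rM_g\otimes Z_g$, its marginal on $A\otimes A$ has rank at most $r$.

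\begin{lemma}\label{lem:entropy}
\emph{(a)} The inequalities \eqref{eq:trivial} hold.

\emph{(b)} Let $r,w>0$. Suppose that $\|(I-P)v\|^2\ge w$ for all unit vectors $v\in R$ and all projections $P$ on $A$ of rank at most $r$. Then, for $0<p<1$,
\[
\Sm p(\Phi_R)\ge\log r-\frac{\log(1/w)}{1-p}.
\]
\end{lemma}

\begin{proof}
(a) Product inputs give the upper bound. For the lower bound, take a unit vector in $R\otimes R'\subset A\otimes E\otimes A'\otimes E'$. Conditioning on a basis of $E'$ writes its $AA'$-marginal as a mixture. Each component has the same non-zero spectrum as the $E$-marginal of the conditional vector. Conditioning further on a basis of $A'$ writes that marginal as a mixture of $E$-marginals of vectors in $R$. So the entropy is at least $\Sm p(\Phi_R)$, and the same holds for $R'$.

(b) The eigenvalues of an output $\sigma$ other than the $\lfloor r\rfloor$ largest are at most $1/r$, and their sum is at least $w$. Hence $\Tr\sigma^p\ge wr^{1-p}$.
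\end{proof}

\section{Violation of multiplicativity at orders below one}\label{sec:low}

\subsection{Three commuting matrices}
Let $q\ge2$ be a power of two. Label the Hermitian Pauli matrices on $A=\C^q$ by $\F_q^2$, through an $\F_2$-linear bijection, and let $W_x$ be the one with label $(x,x^3)$. Put
\[
\eta(Y)=\frac1q\sum_{x\in\F_q}W_xYW_x .
\]
Randomizing with a small-bias set of Pauli matrices is an idea from \cite{AS}.

\begin{lemma}\label{lem:pauli}
If $P$ is a projection on $A$ of rank at most $10^{-6}q$, then $\|\eta(P)\|\le\theta^2$, where $\theta=0.045$.
\end{lemma}

\begin{proof}
Each Pauli matrix other than $I$ is an eigenvector of $\eta$. Its eigenvalue is $q^{-1}\sum_x\chi(yx+zx^3)$ for some $(y,z)\ne(0,0)$, where $\chi$ is the canonical additive character of $\F_q$. By Weil's bound \cite[Theorem 5.38]{LN}, this has modulus at most $2/\sqrt q$. Applying this to the traceless part of $P$ gives
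\[
\|\eta(P)\|\le\tr P+2q^{-1/2}\|P\|_2\le10^{-6}+2\cdot10^{-3}\le\theta^2 .\qedhere
\]
\end{proof}

The matrices $U_x=W_x\otimes W_x$ are commuting Hermitian unitaries. For $i=1,2,3$ in turn, choose a family $(G^{(i)}_x)_{x\in\F_q}$ of size $n_i$ by Lemma \ref{lem:gue}, with $\epsilon=1/100$ and $h=q^2n_1\cdots n_{i-1}$. On $H=A\otimes\C^q\otimes\C^{n_1}\otimes\C^{n_2}\otimes\C^{n_3}$ define
\[
X_i=\frac1{\sqrt q}\sum_xU_x\otimes G^{(i)}_x ,
\]
where $G^{(i)}_x$ acts on $\C^{n_i}$. The $X_i$ are non-zero and Hermitian, and they commute with each other and with all $U_x$. Let
\[
Q=(X_1\ \ X_2\ \ X_3)\colon H\otimes\C^3\to H,\qquad R=\ker Q .
\]
We regard $R$ as a subspace of $A\otimes E$, where $E$ collects all the other factors.

\begin{proposition}\label{prop:three}
If $v\in R$ is a unit vector and $P$ is a projection on $A$ of rank at most $10^{-6}q$, then $\|(I-P)v\|^2\ge1/27$.
\end{proposition}

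\begin{proof}
Lemma \ref{lem:gue}(a) gives $\|X_i\|\le2.02$, so $\|Q\|^2\le13$. Apply it again to $X_iP$, whose coefficients are $B_x=q^{-1/2}U_xP$. Here $\sum B_x^*B_x=P$ and $\sum B_xB_x^*=\eta(P)$. By Lemma \ref{lem:pauli},
\[
\|X_iP\|\le1.06,\qquad\|PX_i^2P-P\|\le2\theta+\theta^2+0.01\le0.11 .
\]
For $i<j$ write $PX_iX_jP=\sum_xB_x\otimes G_x^{(j)}$, where now $B_x=q^{-1/2}PX_iU_xP$. These coefficients are Hermitian because $X_i$ commutes with $U_x$, and
\[
\sum_xB_x^2=PX_i\,\eta(P)\,X_iP\le(1.06\,\theta)^2I .
\]
Hence $\|PX_iX_jP\|\le2.02\cdot1.06\,\theta\le0.1$.

The $3\times3$ block matrix $PQ^*QP-P$ therefore has norm at most $0.11+2\cdot0.1<1/2$. Since $Qv=0$,
\[
\tfrac12\|Pv\|^2\le\|QPv\|^2=\|Q(I-P)v\|^2\le13\,\|(I-P)v\|^2 .
\]
The claim follows from $\|Pv\|^2+\|(I-P)v\|^2=1$.
\end{proof}

\subsection{Violation for two copies}

\begin{theorem}[Optimal violation below order one]\label{thm:two}
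For every $d\ge2$ there is a channel $\Phi$ with output dimension at most $d$ such that, for all $0<p<1$,
\[
\Sm p(\Phi)=\Sm p(\bar\Phi)\ge\log d-\frac{18}{1-p}
\qquad\text{and}\qquad
\Sm p(\Phi\otimes\bar\Phi)\le\log d .
\]
\end{theorem}

\begin{proof}
Let $q$ be the power of two with $d/2<q\le d$, and let $\Phi=\Phi_R$. The first bound follows from Proposition \ref{prop:three} and Lemma \ref{lem:entropy}(b), because $\log(2\cdot10^6)+\log27<18$.

For the second bound, take the middle map of the Koszul complex of $X_1,X_2,X_3$:
\[
\psi=\sqrt{-1}\begin{pmatrix}0&X_3&-X_2\\-X_3&0&X_1\\X_2&-X_1&0\end{pmatrix}.
\]
It is non-zero and Hermitian. Since the $X_i$ commute, $Q\psi=0$, and so $|\psi\rangle\in R\otimes\bar R$. As $\psi$ is linear in the $X_i$, it has the form $\sum_{x\in\F_q}W_x\otimes Z_x$. The output of $|\psi\rangle$ therefore has rank at most $q$.
\end{proof}

\subsection{Gaussian polynomials in annihilation operators}
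For many copies we need an identity like $Q\psi=0$ for every copy at once. Exterior algebras provide it. Let $a_g$ denote the annihilation operators on an exterior algebra, that is, the adjoints of $e_g\wedge\cdot$. They satisfy $a_ga_h^*+a_h^*a_g=\delta_{gh}I$ and $\|\sum z_ga_g\|\le\|z\|_2$.

Let $N\ge2$ and $s=Nk+1$ with $k\ge1$. Let $j$ be the least even integer with $j\ge2\sqrt{\log_2s}$, and put
\[
\ell=2^{8j+1}N,\qquad m=N\ell+1,\qquad L=jm .
\]
Then
\begin{equation}\label{eq:size}
\log s\le L\qquad\text{and}\qquad\log(L^2N^{j+1})\le C\sqrt{\log s}\,\log N .
\end{equation}
In this subsection we assume that $s$ exceeds a large absolute constant and that $L^2N^{j+1}\le\sqrt s$.

Put $A=\Lambda^k\C^s$, $E=(\Lambda^\ell\C^m)^{\otimes j}$ and $E'=(\Lambda^{\ell-1}\C^m)^{\otimes j}$. For $c\in[m]^j$, where $[m]=\{1,\dots,m\}$, define
\[
\kappa_c=\ell^{-j/2}a_{c_1}\otimes\dots\otimes a_{c_j}\colon E\to E' .
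\]
We have $\sum_c\kappa_c^*\kappa_c=I$ and $\sum_c\kappa_c\kappa_c^*=\big(\frac{m-\ell+1}{\ell}\big)^jI\le N^jI$. Since $m/\ell^2\le2^{-8j}$, Lemma \ref{lem:bell} gives
\begin{equation}\label{eq:weak}
\Big\|\sum_cz_c\kappa_c\Big\|^2\le2^{j^2}(m/\ell^2)^{j/2}\|z\|_2^2\le2^{-3j^2}\|z\|_2^2\le s^{-12}\|z\|_2^2 .
\end{equation}
Take independent real standard Gaussians $u_{g,c}$, with $g\in[s]$ and $c\in[m]^j$, and set
\[
Z_g=\sum_cu_{g,c}\,\kappa_c,\qquad
Q=\sum_{g=1}^sa_g\otimes Z_g\colon A\otimes E\to\Lambda^{k-1}\C^s\otimes E',\qquad R=\ker Q .
\]

We use the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tro}. For $d_1\times d_2$ matrices $A_i$ and independent standard Gaussians $u_i$, it states that
\begin{equation}\label{eq:nck}
\EE\Big\|\sum_iu_iA_i\Big\|\le\sqrt{2\log(d_1+d_2)}\,\max\Big\{\Big\|\sum_iA_i^*A_i\Big\|,\Big\|\sum_iA_iA_i^*\Big\|\Big\}^{1/2}.
\end{equation}
All matrix sizes below are at most $e^{CL}$, so the first factor is at most $C\sqrt L$.

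Call $B=(B_1,\dots,B_s)$ \emph{admissible} if the $B_g$ are contractions of a common size, with at most $s^3$ rows and at most $s^3$ columns. Put $T_B=\sum_gB_g\otimes Z_g$ and $\mu(T_B)=\min_{\|v\|=1}\|T_Bv\|$. By \eqref{eq:nck},
\begin{equation}\label{eq:TB}
\EE\|T_B\|\le C\sqrt{LsN^j}.
\end{equation}

\begin{lemma}\label{lem:net}
With positive probability, for every admissible $B$, both $\|T_B\|$ and $\mu(T_B)$ differ from their expectations by at most $1$.
\end{lemma}

\begin{proof}
By \eqref{eq:weak}, both quantities are $s^{-11/2}$-Lipschitz functions of $u$. By Gaussian concentration, each deviates from its mean by more than $1/2$ with probability at most $2e^{-s^{11}/8}$.

There are $s^6$ possible sizes. For each size, the admissible tuples form the unit ball of the norm $\max_g\|B_g\|$ in real dimension at most $2s^7$. This ball has an $s^{-3}$-net with at most $(3s^3)^{2s^7}$ points, and a union bound handles all net points.

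Passing to a nearest net point changes $T_B$ by at most $s^{-3}\sum_g\|Z_g\|$. By \eqref{eq:nck}, $\EE\|Z_g\|\le C\sqrt{LN^j}\le s/2$. By concentration, all $\|Z_g\|$ are at most $s$ with probability close to one. So this passage changes each quantity, and its expectation, by at most $1/s$.
\end{proof}

Let $r=c_0k/(L^2N^j)$, where $0<c_0<1$ is a small absolute constant. Let $P\ne0$ be a projection on $A$ of rank at most $r$. Choose an isometry $V$ onto its range, and an isometry $V'$ onto the span of the ranges of all $a_gV$. This span has dimension at most $s^2$.

\begin{lemma}\label{lem:chaos}
The admissible tuple $B_g=V'^*a_gV$ satisfies $\EE\,\mu(T_B)\ge\frac34\sqrt k$.
\end{lemma}

\begin{proof}
Write $T=T_B=\sum_iu_iA_i$, where $i=(g,c)$ and $A_i=B_g\otimes\kappa_c$. Then $\sum A_i^*A_i=kI$. For a unit vector $x\in A$ we have
\[
\Big\|\sum_ga_gxx^*a_g^*\Big\|=\max_{\|z\|_2=1}\Big\|\sum_gz_ga_gx\Big\|^2\le1 .
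\]
Hence $\beta^2:=\|\sum A_iA_i^*\|\le rN^j=c_0k/L^2$.

Next consider the block matrix $M$ whose $(i,i')$ entry is $A_{i'}^*A_i$. We claim that $\|M\|\le r$. It is the tensor product of $(V^*a_h^*a_gV)_{g,h}$ and $j$ copies of $\ell^{-1}(a_y^*a_x)_{x,y\in[m]}$. After regrouping, the first factor has at most $r\times r$ blocks. Each block has the form $(\langle a_hv,a_gv'\rangle)_{g,h}$ with unit vectors $v,v'$, and so is a contraction. Thus the first factor has norm at most $r$. For the others, $(a_y^*a_x)_{x,y}=I-JJ^*$, where $J$ is the column $(a_x)_x$ acting on $\Lambda^{\ell+1}\C^m$. Since $J^*J=(\ell+1)I$, this matrix has norm at most $\ell$. The claim follows.

Let $T'$ be an independent copy of $T$. The pair $(T+T',T-T')/\sqrt2$ has the same law as $(T,T')$. With Jensen's inequality this gives
\[
\EE\|T^*T-kI\|\le\EE\|T^*T-T'^*T'\|=\EE\|T^*T'+T'^*T\|\le2\,\EE\|T^*T'\| .
\]
Let $\Theta$ be the column $(T^*A_i)_i$. Applying \eqref{eq:nck} conditionally on $T$,
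\[
\EE\|T^*T'\|\le C\sqrt L\,\big(\beta\,\EE\|T\|+\EE\|\Theta\|\big),\qquad \EE\|T\|\le C\sqrt{Lk}.
\]
Now $\Theta=\sum_{i'}u_{i'}\Theta_{i'}$, where $\Theta_{i'}$ is the $i'$-th block column of $M$. We have
\[
\sum_{i'}\Theta_{i'}^*\Theta_{i'}=\sum_iA_i^*\Big(\sum_{i'}A_{i'}A_{i'}^*\Big)A_i\le k\beta^2I,
\qquad\sum_{i'}\Theta_{i'}\Theta_{i'}^*=MM^* .
\]
So \eqref{eq:nck} gives $\EE\|\Theta\|\le C\sqrt L(\beta\sqrt k+r)$. Altogether, for small $c_0$,
\[
\EE\|T^*T-kI\|\le CL(\beta\sqrt k+r)\le C\sqrt{c_0}\,k\le k/4 .
\]
Finally, $\mu(T)\ge\sqrt k-\|T^*T-kI\|/\sqrt k$.
\end{proof}

\begin{proposition}\label{prop:many}
Fix $u\ne0$ as in Lemma \ref{lem:net}. If $v\in R$ is a unit vector and $P$ is a projection on $A$ of rank at most $r$, then $\|(I-P)v\|^2\ge1/(CLN^{j+1})$.
\end{proposition}

\begin{proof}
We may assume $P\neq0$. Put $y=QPv$. By Lemmas \ref{lem:net} and \ref{lem:chaos},
\[
\|y\|\ge\big(\tfrac34\sqrt k-1\big)\|Pv\|\ge\tfrac12\sqrt k\,\|Pv\| .
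\]
Let $V''$ be an isometry onto the span of the ranges of all $a_g^*V'$, which has dimension at most $s^3$. The vector $y$ lies in the range of $V'\otimes I$. On that range, $Q^*$ is the adjoint of $T_{B'}$ for the admissible tuple $B'_g=V'^*a_gV''$. So \eqref{eq:TB} and Lemma \ref{lem:net} give $\|Q^*y\|\le C\sqrt{LsN^j}\,\|y\|$. Since $y=-Q(I-P)v$,
\[
\|y\|^2=-\langle Q^*y,(I-P)v\rangle\le C\sqrt{LsN^j}\,\|y\|\,\|(I-P)v\| .
\]
Therefore $k\|Pv\|^2\le CLsN^j\|(I-P)v\|^2$. The claim follows because $s\le2Nk$.
\end{proof}

\subsection{Violation for many copies}

\begin{theorem}[Many copies]\label{thm:many}
There is an absolute constant $C$ with the following property. For all $N\ge2$ and $s=Nk+1$ with $k\ge1$, there is a channel $\Phi$ such that, for all $0<p<1$,
\[
\Sm p(\Phi)\ge\log s-\frac{C\sqrt{\log s}\,\log N}{1-p}
\qquad\text{and}\qquad
\Sm p(\Phi^{\otimes N})\le\log s .
\]
\end{theorem}

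\begin{proof}
If the assumptions following \eqref{eq:size} fail, the lower bound is negative for a suitable $C$, and the identity channel will do. Otherwise take $\Phi=\Phi_R$. The first bound follows from Proposition \ref{prop:many}, Lemma \ref{lem:entropy}(b) and \eqref{eq:size}.

For $g\in[s]$ define $\omega_g\in A^{\otimes N}$ as follows. Its coefficient at the standard basis vector $e_{I_1}\otimes\dots\otimes e_{I_N}$ is the scalar $\lambda$ in
\[
e_g\wedge e_{I_1}\wedge\dots\wedge e_{I_N}=\lambda\,e_1\wedge\dots\wedge e_s .
\]
These vectors are non-zero and mutually orthogonal. Let a superscript $(i)$ denote action on the $i$-th copy. The coefficients of $a_h^{(i)}\omega_g$ are obtained by inserting $e_h$ before the $i$-th factor. Moving $e_h$ next to $e_g$ costs the sign $(-1)^{k(i-1)}$, which does not depend on $g$ or $h$. Hence
\[
a_h^{(i)}\omega_g=-a_g^{(i)}\omega_h .
\]
Since $m=N\ell+1$, the same definition gives vectors $\omega'_x\in(\Lambda^\ell\C^m)^{\otimes N}$ for $x\in[m]$. Put $\omega'_c=\omega'_{c_1}\otimes\dots\otimes\omega'_{c_j}\in E^{\otimes N}$. As $j$ is even, $\kappa_{c'}^{(i)}\omega'_c=\kappa_c^{(i)}\omega'_{c'}$.

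Consider the non-zero vector $\psi=\sum_{g,c}u_{g,c}\,\omega_g\otimes\omega'_c$. For each $i$,
\[
Q^{(i)}\psi=\sum_{g,c,h,c'}u_{g,c}\,u_{h,c'}\;a_h^{(i)}\omega_g\otimes\kappa_{c'}^{(i)}\omega'_c=0,
\]
because the summand changes sign when $(g,c)$ and $(h,c')$ are exchanged. Thus $\psi\in R^{\otimes N}$. Its marginal on $A^{\otimes N}$ is supported on the span of $\omega_1,\dots,\omega_s$, and so has rank at most $s$.
\end{proof}

For fixed $N$, this and \eqref{eq:trivial} give \eqref{eq:r3}. Taking instead $N=\lceil(\log k)^2\rceil$ and $k\to\infty$ gives the following.

\begin{corollary}[Failure of weak additivity]
There is a sequence of channels $\Phi_k$ such that, for every $0<p<1$,
\[
\Sm p(\Phi_k)\longrightarrow\infty\qquad\text{and}\qquad
\inf_{N\ge1}\frac1N\Sm p(\Phi_k^{\otimes N})\longrightarrow0 .
\]
\end{corollary}

\section{Violation of additivity of the von Neumann entropy}\label{sec:vn}

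\subsection{An approximate involution}
In this section asymptotic notation refers to an integer $b\to\infty$, and we put
\[
\ell=\log b,\qquad m=\lceil\ell^5\rceil,\qquad s=mb,\qquad\xi=\ell^{-3/2}.
\]
Note that $\xi\log s\to0$.

Choose $2m$ families of $b$ GUEs one after another by Lemma \ref{lem:gue}. Each time take $\epsilon=b^{-2}$, and let $h$ be the product of the sizes already chosen. Each family acts on its own tensor factor. Call the first $m$ families $(A_{c,x})_{x\in[b]}$ and the last $m$ families $(B_{c,x})_{x\in[b]}$, where $c\in[m]$. Let $\gamma_1,\dots,\gamma_m$ be anticommuting Hermitian unitaries on one further factor. Let $A$ be the product of the first $m$ factors, and $E$ the product of all the others. Define
\[
X_c=\frac1{\sqrt b}\sum_xA_{c,x}\otimes B_{c,x},\qquad
D=\frac1{\sqrt m}\sum_cX_c\otimes\gamma_c .
\]
Since the $X_c$ commute, $D^2=\frac1m\sum_cX_c^2$.

\begin{lemma}\label{lem:D}
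The Hermitian operator $D$ has the following properties.
\begin{itemize}
\item[(a)] $\tr D=0$, $\tr D^2=1+O(1/b)$ and $\tr(D^2-I)^2=O(1/m)$.
\item[(b)] If $P$ is a projection on $A$ of rank at most $b/\ell^9$, then $\|PDP\|=O(\xi)$ and $\|DP\|\le1+O(\xi)$.
\item[(c)] If $u\in A\otimes E$ has norm at most $1$ and Schmidt rank at most $s^{1/8}$, then every projection $P'$ on $A$ satisfies
\[
\|P'Du\|\le\|u\|\sqrt{\rank(P')/s}+O(\xi).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The $\gamma_c$ are traceless. Lemma \ref{lem:gue} gives $\|X_c\|\le7$ and $\tr X_c^2=1+O(1/b)$. The operators $X_c^2-I$ act on different tensor factors, so the off-diagonal terms in $\tr(D^2-I)^2$ factorize and contribute $O(b^{-2})$. The diagonal terms contribute $O(1/m)$.

(b) For a unit vector $v$, the bound $\|\sum_xz_xA_{c,x}\|\le3\|z\|_2$ gives $\|\sum_xA_{c,x}vv^*A_{c,x}\|\le9$. Together with Lemma \ref{lem:gue}(b), this yields
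\[
\Big\|\frac1b\sum_xA_{c,x}PA_{c,x}\Big\|\le9\ell^{-9},\qquad
\Big\|\frac1b\sum_xA_{c,x}^2\Big\|\le1+4b^{-1/2}.
\]
Lemma \ref{lem:gue}(a) for the family $(B_{c,x})_x$ now gives $\|PX_cP\|=O(\ell^{-9/2})$ and $\|X_cP\|\le1+O(\ell^{-9/2})$. Hence $\|PDP\|=O(\sqrt m\,\ell^{-9/2})=O(\xi)$. The other bound follows from $\|DP\|^2=\|\frac1m\sum_cPX_c^2P\|$.

(c) Write $D=s^{-1/2}\sum_gA_g\otimes B'_g$, where $g=(c,x)$ and $B'_g=B_{c,x}\otimes\gamma_c$. We claim that
\begin{equation}\label{eq:haag}
\Big\|\sum_{g,h}z_{gh}(A_gA_h-\delta_{gh}I)\Big\|\le7m\|z\|_2\qquad(z\in M_s(\C)),
\end{equation}
and that the same holds for the $B'_g$. Split $z$ into $m^2$ blocks $z^{cc'}$. A diagonal block contributes at most $4\|z^{cc}\|_2$, by Lemma \ref{lem:gue}(b). For an off-diagonal block, apply Lemma \ref{lem:gue}(a) to the later family, with linear combinations of the earlier family as coefficients. Then $\alpha,\beta\le3\|z^{cc'}\|_2$, so the contribution is at most $7\|z^{cc'}\|_2$. The unitary factors $\gamma_c\gamma_{c'}$ do not change these norms. The Cauchy--Schwarz inequality now gives \eqref{eq:haag}.

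Let $u=\sum_i\sigma_i\,v_i\otimes v'_i$ be the Schmidt decomposition. Let $F$ be the matrix with columns $A_gv_i$, and $F'$ the matrix with columns $B'_gv'_i$, both indexed by $(g,i)$. By \eqref{eq:haag} and duality, for each pair $i,i'$,
\[
\sum_{g,h}\big|\langle A_gv_i,A_hv_{i'}\rangle-\delta_{gh}\delta_{ii'}\big|^2\le49m^2 .
\]
Hence $\|\,|F|-I\|_2\le\|F^*F-I\|_2\le7ms^{1/8}$, and likewise for $F'$.

The coefficient matrix of $Du$ is $F\Sigma F'^T$, where $\Sigma$ is diagonal with entries $\sigma_i/\sqrt s$. Take polar decompositions $F=V|F|$ and $F'=V'|F'|$. Since $\|\Sigma\|\le\|u\|/\sqrt s$,
\[
\|F\Sigma F'^T-V\Sigma V'^T\|_2=O(m^2s^{-1/4})=O(\xi).
\]
Finally, $\|P'V\Sigma V'^T\|_2\le\|P'\|_2\|\Sigma\|\le\|u\|\sqrt{\rank(P')/s}$.
\end{proof}

The next proposition says that, up to $o(1)$, no vector almost fixed by $D$ has less entropy than the distribution $(\frac12,\frac1{2s},\dots,\frac1{2s})$.

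\begin{proposition}\label{prop:vn}
Uniformly over unit vectors $v\in A\otimes E$ with $\|Dv-v\|\le\xi$,
\[
S_1(\Tr_Evv^*)\ge\log2+\tfrac12\log s-o(1).
\]
\end{proposition}

\begin{proof}
Fix $0<\tau<1$ and consider the thresholds
\[
t_0=s^{-1/8}\ >\ t_1=\ell^9/b\ >\ t_2=\frac{1+\tau}{2s}.
\]
Let $P_i$ be the spectral projection of $\sigma=\Tr_Evv^*$ for the eigenvalues above $t_i$. Put $u_i=P_iv$ and $w_i=\|u_i\|^2$. Then $\rank P_i\le1/t_i$ and $w_0\le w_1\le w_2$.

Firstly, Lemma \ref{lem:D}(b) applies to $P_0$ and $P_1$. For $i=0,1$ it gives $\|Du_i\|^2\le w_i+O(\xi)$, more precisely $\|Du_i\|\le(1+O(\xi))\sqrt{w_i}$, and
\[
\langle Du_i,v-u_i\rangle=\langle u_i,Dv\rangle-\langle u_i,Du_i\rangle=w_i+O(\xi).
\]
For $i=1$, the Cauchy--Schwarz inequality gives $w_1\le\sqrt{w_1(1-w_1)}+O(\xi)$, and hence $w_1\le\frac12+O(\xi)$. For $i=0$, expanding the square gives $\|v-u_0-Du_0\|^2\le1-2w_0+O(\xi)$. With $\Delta=|\frac12-w_0|+\xi$, these facts imply
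\begin{equation}\label{eq:Delta}
\begin{gathered}
1-w_0\ge\tfrac12+\Delta-O(\xi),\qquad w_1-w_0\le\Delta+O(\xi),\\
\|v-u_0-Du_0\|=O(\sqrt\Delta).
\end{gathered}
\end{equation}

Secondly, put $P'=P_2-P_0$ and $y=w_2-w_0$, so that $\rank P'\le y/t_2$. By \eqref{eq:Delta} and Lemma \ref{lem:D}(c),
\[
\sqrt y=\|P'(v-u_0)\|\le\|P'Du_0\|+O(\sqrt\Delta)\le\sqrt{\frac{2w_0}{1+\tau}}\,\sqrt y+O(\sqrt\Delta).
\]
Since $2w_0\le1+O(\xi)$, we obtain $y=O_\tau(\Delta)$.

Thirdly, sum $\lambda\log(1/\lambda)$ over the eigenvalues of $\sigma$ in the four ranges cut out by the thresholds. Those above $t_0$ are at most $w_0$, so
\[
S_1(\sigma)\ge w_0\log\frac1{w_0}+(1-w_0)\log\frac1{t_2}-(w_1-w_0)\log\frac{t_0}{t_2}-y\log\frac{t_1}{t_2}.
\]
Here $w_0\log(1/w_0)\ge\frac12\log2-O(\Delta)$. Moreover,
\[
\log\frac1{t_2}\ge\log s,\qquad\log\frac{t_0}{t_2}\le\frac78\log s+\log2,\qquad\log\frac{t_1}{t_2}=O(\log\ell).
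\]
Inserting \eqref{eq:Delta} and $y=O_\tau(\Delta)$, and using $\xi\log s\to0$, we find
\[
S_1(\sigma)\ge\frac12\log2+\frac12\log\frac{2s}{1+\tau}+\Delta\Big(\frac18\log s-O_\tau(\log\ell)\Big)-o(1).
\]
The coefficient of $\Delta$ is positive for large $b$. Since $\tau$ is arbitrary, the claim follows.
\end{proof}

\subsection{Turning a penalty into a channel}
We enforce the condition $Dv\approx v$ with the channel extension of Shor \cite{Shor}.

\begin{lemma}\label{lem:shor}
Let $K\ge0$ be an operator on $A\otimes E$, and let $\epsilon>0$. There is a channel $\Phi$ with input space $A\otimes E$ such that all one-copy inputs $\rho$ and two-copy inputs $\rho'$ satisfy
\begin{gather*}
\big|S_1(\Phi(\rho))-S_1(\Tr_E\rho)-\Tr K\rho\big|\le\epsilon,\\
\big|S_1((\Phi\otimes\bar\Phi)(\rho'))-S_1(\Tr_{E\otimes E}\rho')-\Tr(K\otimes I+I\otimes\bar K)\rho'\big|\le\epsilon .
\end{gather*}
\end{lemma}

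\begin{proof}
For a large integer $M$ put $\pi=\|K\|/\log M<1$, and define
\[
\Phi(\rho)=(1-\pi)\Tr_E\rho\ \oplus\ \frac{\Tr K\rho}{\log M}\cdot\frac{I_M}M\ \oplus\ \frac{\Tr(\|K\|I-K)\rho}{\log M}.
\]
This is a channel. Its outputs have three diagonal blocks, and those of $\Phi\otimes\bar\Phi$ have nine. In each block, every $I_M/M$ that occurs is a tensor factor. It contributes $\log M$ times the probability of that block, and these contributions add up to the terms containing $K$. The first block is the partial trace, with weight $1-\pi$ or $(1-\pi)^2$. The remaining error is $O(\pi\log(e/\pi)+\pi\log\dim A)$, which tends to zero as $M\to\infty$.
\end{proof}

\subsection{Additivity violation}

\begin{theorem}[Optimal violation of additivity]\label{thm:vn}
There are channels $\Phi_b$ such that, as $b\to\infty$, both
\[
\Sm1(\Phi_b)=\Sm1(\bar\Phi_b)\qquad\text{and}\qquad\Sm1(\Phi_b\otimes\bar\Phi_b)
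\]
equal $\log2+\frac12\log s+o(1)$, where $s=b\lceil(\log b)^5\rceil$.
\end{theorem}

\begin{proof}
Let $\Phi_b$ be given by Lemma \ref{lem:shor} with $K=\ell^4(D-I)^2$ and $\epsilon=1/b$. Take a unit input vector $v$. If $\langle v,Kv\rangle\ge\ell$, the output entropy is at least $\ell-1/b$, which exceeds $\log2+\frac12\log s$ for large $b$. Otherwise $\|Dv-v\|\le\xi$, and Proposition \ref{prop:vn} applies. Hence
\[
\Sm1(\Phi_b)\ge\log2+\tfrac12\log s-o(1).
\]

For two copies use $|\psi\rangle$ with $\psi=I+D$. By Lemma \ref{lem:D}(a), each of the two penalty terms equals
\[
\frac{\tr K\psi^2}{\tr\psi^2}=\frac{\ell^4\tr(D^2-I)^2}{1+\tr D^2}=O(1/\ell).
\]
The operator $\psi$ is a sum of $s+1$ elementary tensors, so the marginal of $|\psi\rangle$ on $A\otimes A$ has rank at most $s+1$. The vector $|I\rangle$ is a product across the cut between $A\otimes A$ and $E\otimes E$. Therefore the largest eigenvalue $\lambda$ of this marginal satisfies
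\[
\lambda\ge|\langle I|\psi\rangle|^2=\frac1{1+\tr D^2}=\frac12+O(1/b).
\]
The entropy of the marginal is at most $\log2+(1-\lambda)\log s$. Thus
\[
\Sm1(\Phi_b\otimes\bar\Phi_b)\le\log2+\tfrac12\log s+o(1).
\]
The first inequality of \eqref{eq:trivial} completes the proof.
\end{proof}

\section{Discussions}\label{sec:disc}

Theorems \ref{thm:two} and \ref{thm:vn} also hold for the tensor square of a single channel. Following \cite{FW}, add an input qubit that is measured, selects $\Phi$ or $\bar\Phi$, and is then discarded. The new channel has the same output space and the same minimum output entropies, and its square can act as $\Phi\otimes\bar\Phi$.

Our results leave two questions unanswered at $p=1$. The first is whether the violation can be $\log d-O(1)$ when both outputs have dimension $d$. Theorem \ref{thm:vn} is optimal in terms of the entropy, but its output dimension is very large. Theorem \ref{thm:two} is optimal in terms of the dimension, but its constant diverges as $p\to1$. The second is whether weak additivity holds for the von Neumann entropy. Theorem \ref{thm:vn} shows that its constant cannot exceed $1/2$. The proof of Theorem \ref{thm:many} does not reach this case, because it shows only that a small part of each output is spread out. Finally, our channels are random, and we give no bound on the input dimensions in Theorems \ref{thm:two} and \ref{thm:vn}.

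\appendix
\section{Norms of polynomials in annihilation operators}

The following is a version of the bound of Yang \cite{Yang} and Bell \cite{Bell} on fermionic reduced density matrices. We follow their argument and keep track of the constant.

\begin{lemma}\label{lem:bell}
On the $j$-th tensor power of the exterior algebra of $\C^m$, the operator $T=\sum_{c\in[m]^j}z_c\,a_{c_1}\otimes\dots\otimes a_{c_j}$ satisfies
\[
\|T\|^2\le2^{j^2}m^{\lfloor j/2\rfloor}\|z\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\Gamma_j$ be the supremum of $\|T\|^2/\|z\|_2^2$, so that $\Gamma_0=1$. Splitting off the first factor and using the Cauchy--Schwarz inequality gives $\Gamma_j\le m\Gamma_{j-1}$. This is the induction step for even $j$.

For $J\subset[j]$ and $y\in[m]^{[j]\setminus J}$, put
\[
T_{J,y}=\sum_{c:\ c|_{[j]\setminus J}=y}z_c\bigotimes_{i\in J}a_{c_i}.
\]
Using $a_xa_{x'}^*=\delta_{xx'}I-a_{x'}^*a_x$ in each factor, we get
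\[
TT^*=\sum_{J\subset[j]}(-1)^{|J|}\sum_yT_{J,y}^*T_{J,y}.
\]
If $j$ is odd, the term $J=[j]$ is $-T^*T$, and only the $2^{j-1}$ sets of even size contribute positively. Hence $\Gamma_j\le2^{j-1}\max_{i<j}\Gamma_i$, which is the induction step for odd $j$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} A. Ambainis and A. Smith, Small pseudo-random families of matrices: derandomizing approximate quantum encryption, Proc. RANDOM 2004.
\bibitem{ASW} G. Aubrun, S. Szarek and E. Werner, Nonadditivity of R\'enyi entropy and Dvoretzky's theorem, J. Math. Phys. 51 (2010).
\bibitem{BCN} S. Belinschi, B. Collins and I. Nechita, Almost one bit violation for the additivity of the minimum output entropy, Comm. Math. Phys. 341 (2016).
\bibitem{Bell} J. S. Bell, On a conjecture of C. N. Yang, Phys. Lett. 2 (1962).
\bibitem{CLW} H.-C. Cheng, B. Lovitz and P. Wu, Explicit channels with unbounded gains in classical communication using entangled inputs, arXiv:2609.26743.
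\bibitem{Col} B. Collins, Haagerup's inequality and additivity violation of the minimum output entropy, Houston J. Math. 44 (2018).
\bibitem{CY} B. Collins and S.-G. Youn, Additivity violation of the regularized minimum output entropy, Doc. Math. 27 (2022).
\bibitem{CHLMW} T. Cubitt, A. Harrow, D. Leung, A. Montanaro and A. Winter, Counterexamples to additivity of minimum output $p$-R\'enyi entropy for $p$ close to $0$, Comm. Math. Phys. 284 (2008).
\bibitem{FHS} M. Fukuda, T. Hasebe and S. Sato, Additivity violation of quantum channels via strong convergence to semi-circular and circular elements, arXiv preprint (2021).
\bibitem{FW} M. Fukuda and M. Wolf, Simplifying additivity problems using direct sum constructions, J. Math. Phys. 48 (2007).
\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group, Ann. of Math. 162 (2005).
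\bibitem{Has} M. Hastings, Superadditivity of communication capacity using entangled inputs, Nature Physics 5 (2009).
\bibitem{HW} P. Hayden and A. Winter, Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$, Comm. Math. Phys. 284 (2008).
\bibitem{LLNW} D. Leung, B. Lovitz, I. Nechita and P. Wu, Counterexamples to additivity of minimum output $p$-R\'enyi entropy of quantum channels for all $p\ge0$, arXiv:2607.15210.
\bibitem{LN} R. Lidl and H. Niederreiter, Finite Fields, 2nd ed., Cambridge University Press, 1997.
\bibitem{Mon} A. Montanaro, Weak multiplicativity for random quantum channels, Comm. Math. Phys. 319 (2013).
\bibitem{Salek} F. Salek, A.-R. Negari, G. Smith, J. Eisert and D. Leung, Nonadditivity in fermionic quantum Shannon theory, arXiv:2610.06758.
\bibitem{Shor} P. Shor, Equivalence of additivity questions in quantum information theory, Comm. Math. Phys. 246 (2004).
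\bibitem{SG} L. Shou and A. Gorshkov, A constructive violation of additivity of minimum output von Neumann entropy, arXiv:2609.23946.
\bibitem{Tro} J. Tropp, An introduction to matrix concentration inequalities, Found. Trends Mach. Learn. 8 (2015).
\bibitem{Wang} J. Wang, Unbounded Holevo additivity gaps in finite dimensions, arXiv:2609.18222.
\bibitem{Yang} C. N. Yang, Some properties of the reduced density matrix, J. Math. Phys. 4 (1963).
\bibitem{ZCW} G. Zhen, R. Chen and X. Wang, Closed-form arbitrary-gap R\'enyi nonadditivity above any positive order via direct products of free groups and high-girth graphs, arXiv:2610.06533.
\bibitem{ZZCW} G. Zhen, C. Zhu, R. Chen and X. Wang, Almost one bit violation of minimum-output R\'enyi entropy additivity simultaneously at all orders, arXiv:2609.18747.
\end{thebibliography}

\end{document}
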